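\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{exmp}{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rd}{{\R^d}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}

\title{The Payne--P\'olya--Weinberger problem\\ for unimodal L\'evy processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

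\begin{document}
\maketitle

\begin{abstract}
We find the optimal upper bound for the second Dirichlet eigenvalue in terms of the first one, for every isotropic unimodal pure-jump L\'evy process with infinite L\'evy measure in dimension $d\ge2$. The bound is the value of a radial variational problem. If the L\'evy density is positive, then no bounded open set attains it. In particular, the Payne--P\'olya--Weinberger inequality fails for the fractional Laplacian of every order $0<\alpha<2$.
\end{abstract}

\section{Introduction and preliminaries}

\subsection{Motivation}

In large time the Dirichlet heat kernel $p_D(t,x,y)$ of a bounded open set $D\subset\Rd$ is governed by two numbers. If $\lambda_1(D)\le\lambda_2(D)$ are the lowest Dirichlet eigenvalues and $\phi$ is a normalized ground state, then the operator on $L^2(D)$ with the kernel
\[
e^{\lambda_1t}p_D(t,x,y)-\phi(x)\phi(y)
\]
has norm $e^{-(\lambda_2-\lambda_1)t}$. Thus $\lambda_1$ is the rate of killing, and $\lambda_2-\lambda_1$ is the rate at which the heat kernel becomes a product. We determine the closure of the set of all possible pairs $(\lambda_1,\lambda_2)$ for unimodal L\'evy processes, without scaling conditions on the process or regularity conditions on the set.

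For the Laplacian this is a classical question. In 1956 Payne, P\'olya and Weinberger \cite{PPW} conjectured that
\begin{equation}\label{eq:PPW}
\frac{\lambda_2(D)}{\lambda_1(D)}\le\frac{\lambda_2(B)}{\lambda_1(B)},\qquad\text{where $B$ is a ball,}
\end{equation}
and in 1992 Ashbaugh and Benguria \cite{AB} published a proof for all dimensions.

For jump processes, sharp estimates of $p_D$ in $C^{1,1}$ sets were obtained in 2010 by Chen, Kim and Song \cite{CKS} in the stable case. In 2014 Bogdan, Grzywny and Ryznar \cite{BGR} proved an approximate factorization of $p_D$ for unimodal processes with scaling, and they bounded $\lambda_1$ to control its constants in large time. The first eigenvalue is by now well understood. For stable processes it satisfies the Faber--Krahn inequality \cite{BLM}, even in sharp quantitative form \cite{GNR}, and its role in the decay of survival probabilities of general symmetric L\'evy processes is the subject of \cite{KMPW}. Lower bounds for $\lambda_2-\lambda_1$ were studied in \cite{BK,DK,Kw,Ch}.

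Less is known about upper bounds for $\lambda_2$; see \cite{Fr} for a survey of eigenvalue inequalities. The closest result known to us is that of Harrell and Y{\i}ld{\i}r{\i}m Yolcu \cite{HY}, who proved in 2009 that $\lambda_2/\lambda_1\le(d+1)/(d-1)$ for the Cauchy process. For Neumann conditions, Bobkov and Parini \cite{BP} recently showed that the fractional Szeg\H{o}--Weinberger inequality is not valid. As far as we know, \eqref{eq:PPW} has been neither proved nor disproved for the fractional Laplacian of any order.

We now summarize our results. Let $d\ge2$, let $\nu$ be the L\'evy density, and let $-A$ be the generator of the process. To a function $u\ge0$ on $\Rd$ we attach the Poincar\'e constant
\[
\gamma(u)=\inf\left\{\frac{\frac12\iint(f(x)-f(y))^2u(x)u(y)\nu(x-y)\,dxdy}{\int f^2u^2\,dx}:\ \int fu^2\,dx=0\right\},
\]
and for $\lambda>0$ we let
\[
\gamma^*(\lambda)=\max\{\gamma(u):\ u\ge0\text{ is \emph{radial}},\ \|u\|_2=1,\ Au\le\lambda u\}.
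\]
This problem involves only functions of one real variable, see Remark~\ref{rem:1d}.

Every bounded open set satisfies
\[
\lambda_2(D)-\lambda_1(D)\le\gamma^*(\lambda_1(D)),
\]
and the bound is optimal at each level $\lambda_1$. In fact, the pairs $(\lambda_1,\lambda_2)$ of smooth connected sets are dense in the region $\lambda_1\le\lambda_2\le\lambda_1+\gamma^*(\lambda_1)$. This is Theorem~\ref{thm:main}(i).

If $\nu>0$, then for \emph{every} bounded open set $D$ there is a bounded smooth connected set $D'$ such that
\[
\lambda_1(D')<\lambda_1(D)\qquad\text{and}\qquad\lambda_2(D')>\lambda_2(D).
\]
So the ball is not extremal, and neither is any other bounded open set. This is Theorem~\ref{thm:main}(ii).

If $A=(-\Delta)^{\alpha/2}$, $0<\alpha<2$, then $\Lambda(d,\alpha)=\sup_D\lambda_2(D)/\lambda_1(D)$ satisfies
\[
\frac{\lambda_2(B)}{\lambda_1(B)}<\Lambda(d,\alpha)=1+\gamma^*(1)\le\frac{d+\alpha}{d-\alpha}.
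\]
The right side is exact to the first order as $\alpha\to0$, while $\Lambda(d,\alpha)$ tends to the constant of Ashbaugh and Benguria as $\alpha\to2$. This is Theorem~\ref{thm:stable}. For the geometric stable process of index $\beta$ we get the explicit value $\sup_D(\lambda_2-\lambda_1)=2\beta/d$, see Example~\ref{ex:geo}.

The main new tool is Theorem~\ref{thm:sym}: taking quadratic means of the ground state over spheres with a suitable center does not decrease the spectral gap. It takes the place of the rearrangements used in \cite{AB}. We borrow several classical ideas. The convexity of the energy in $u^2$ is standard \cite[Chapter~7]{LL}. The topological choice of the center goes back to Weinberger \cite{We}, and the conformal test functions of Section~\ref{sec:stable} to Hersch \cite{He}. That many small holes act as a potential is the ``strange term'' of Cioranescu and Murat \cite{CM}; see \cite{CaM,Fo} for the fractional Laplacian and \cite{BD,GKL} for uses of homogenization in shape optimization. We prove the version needed for general $\nu$.

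Some questions remain open. We have no closed formula for $\Lambda(d,\alpha)$ at a fixed $\alpha$, and we do not know whether the radial maximizer is unique. Our sets $D'$ have holes, so \eqref{eq:PPW} may still hold for convex sets. We do not treat $d=1$.

The rest of this section fixes the notation. The upper bound is proved in Section~\ref{sec:upper}, and the sets which nearly attain it are constructed in Section~\ref{sec:lower}. We combine the two in Section~\ref{sec:range}. Section~\ref{sec:stable} concerns stable processes and Section~\ref{sec:ex} gives further examples.

\subsection{The free process}

Throughout, $d\ge2$, $\|\cdot\|$ is the norm of $L^2=L^2(\Rd)$, $B_r=\{x:|x|<r\}$, and open sets are nonempty. We fix a nonnegative radial nonincreasing function $\nu(x)=\nu(|x|)$ on $\Rd\setminus\{0\}$ such that
\[
\int(1\wedge|z|^2)\nu(z)\,dz<\infty,\qquad\int\nu(z)\,dz=\infty.
\]
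The corresponding unimodal L\'evy process has the exponent $\psi(\xi)=\int(1-\cos\xi\cdot z)\nu(z)\,dz$ and the semigroup $P_t=e^{-tA}$, where $A$ is the Fourier multiplier $\psi$, that is,
\[
Au(x)=\mathrm{p.v.}\int(u(x)-u(y))\nu(x-y)\,dy.
\]
Its Dirichlet form is
\[
\cE(u,v)=\frac12\iint(u(x)-u(y))(v(x)-v(y))\nu(x-y)\,dxdy.
\]
We write $\cE(u)=\cE(u,u)$ and equip $\cF=\{u\in L^2:\cE(u)<\infty\}$ with the norm $(\cE(u)+\|u\|^2)^{1/2}$.

We have $\psi(\xi)\le C(1+|\xi|^2)$. The Riemann--Lebesgue lemma, applied to $\nu\wedge M$ with large $M$, shows that $\psi(\xi)\to\infty$ as $|\xi|\to\infty$. Hence bounded subsets of $\cF$ are relatively compact in $L^2_{loc}$. Pruitt's function $h(R)=\int(1\wedge|z|^2/R^2)\nu(z)\,dz$ tends to $0$ as $R\to\infty$.

Let $\Lip$ be the class of bounded Lipschitz functions on $\Rd$. For $u\in L^2$ and a scalar or vector $f\in\Lip$ we put
\[
K_u(f)=\frac12\iint|f(x)-f(y)|^2u(x)u(y)\nu(x-y)\,dxdy,\qquad
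\Var_u(f)=\inf_c\int|f-c|^2u^2\,dx.
\]
Since $2|u(x)u(y)|\le u(x)^2+u(y)^2$,
\begin{equation}\label{eq:q}
|K_u(f)|\le\int q_fu^2\,dx,\qquad\text{where}\quad q_f(x)=\frac12\int|f(x+z)-f(x)|^2\nu(z)\,dz.
\end{equation}
The function $q_f$ is bounded, so $K_u(f)$ is continuous in $u\in L^2$. If $u\in\cF$ and $f\in\Lip$ is real, then $fu\in\cF$, and expanding the squares gives the usual ground state identity,
\begin{equation}\label{eq:gs}
\cE(fu)=\cE(u,f^2u)+K_u(f).
\end{equation}

\begin{definition}
Let $0\le u\in L^2$, $u\ne0$. We denote by $\gamma(u)$ the largest number such that
\[
\gamma(u)\Var_u(f)\le K_u(f),\qquad f\in\Lip.
\]
For $\lambda>0$ we write $u\in\cS_\lambda$ if $Au\le\lambda u$ in the sense of distributions, that is, if $\int uAv\le\lambda\int uv$ for all $0\le v\in C_c^\infty(\Rd)$. We let $\gamma^*(\lambda)=\sup\{\gamma(u):u\in\cS_\lambda\text{ is radial}\}$.
\end{definition}

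The functional $\gamma$ is finite and upper semicontinuous in $L^2$. It does not change if $u$ is multiplied by a positive constant or composed with an isometry. The classes $\cS_\lambda$ increase with $\lambda$.

\begin{lem}\label{lem:S}
Let $0\le u\in L^2$, $u\ne0$. Then $u\in\cS_\lambda$ if and only if $P_tu\ge e^{-\lambda t}u$ for all $t>0$. In this case $u$ is bounded and $\cE(u)\le\lambda\|u\|^2$.
\end{lem}

\begin{proof}
For the ``if'' part we integrate against $0\le v\in C_c^\infty(\Rd)$ and differentiate at $t=0$.

Let $u\in\cS_\lambda$ and $w=u*\eta$, where $\eta\in C_c^\infty(\Rd)$ is a probability density. Then $w$ is smooth, vanishes at infinity, lies in the $L^2$-domain of $A$, and $Aw\le\lambda w$ pointwise. So $t\mapsto e^{\lambda t}P_tw$ is nondecreasing and $\cE(w)\le\lambda\|u\|^2$. Let $k=\nu\wedge M$, with $M$ so large that $\|k\|_1>\lambda$. At a maximum point $x$ of $w$,
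\[
\lambda w(x)\ge Aw(x)\ge\int(w(x)-w(y))k(x-y)\,dy\ge\|k\|_1w(x)-\|k\|\,\|u\|.
\]
This bounds $w$ independently of $\eta$. It remains to let $\eta$ tend to the Dirac mass.
\end{proof}

\subsection{Dirichlet condition}

Let $G\subset\Rd$ be open and let $V\ge0$ be Borel and locally bounded on $G$. We put $\cE_V(u)=\cE(u)+\int_GVu^2$ and
\[
\lambda_k(G,V)=\inf_L\max\{\cE_V(u):u\in L,\ \|u\|=1\},
\]
where $L$ runs over the $k$-dimensional subspaces of $C_c^\infty(G)$. Equivalently, $L$ may be taken in $\cF_{G,V}$, the closure of $C_c^\infty(G)$ in the norm $(\cE_V(u)+\|u\|^2)^{1/2}$. By mollification, $\cF_{G,V}$ contains each $u\in\cF$ with compact support in $G$. If $V=0$, then we omit it from the notation.

For a bounded open set $D$, $(\cE,\cF_D)$ is the Dirichlet form of the semigroup $P_t^D$ of the process killed on leaving $D$ \cite[Section~4.4]{FOT}. The space $\cF_D$ embeds compactly in $L^2$, so $0<\lambda_1(D)\le\lambda_2(D)\le\dots$ are the Dirichlet eigenvalues. Since $\cE(|u|)\le\cE(u)$, there is an eigenfunction $\phi\ge0$ for $\lambda_1(D)$. We extend it by zero outside $D$.

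\begin{lem}\label{lem:D}
We have $\phi\in\cS_{\lambda_1(D)}$ and $\lambda_2(D)-\lambda_1(D)\le\gamma(\phi)$.
\end{lem}

\begin{proof}
The first claim follows from $P_t\phi\ge P_t^D\phi=e^{-\lambda_1t}\phi$. Let $f\in\Lip$ be real and $\int f\phi^2=0$. Then $f\phi,f^2\phi\in\cF_D$ and $f\phi\perp\phi$. By \eqref{eq:gs},
$\lambda_2\|f\phi\|^2\le\cE(f\phi)=\lambda_1\|f\phi\|^2+K_\phi(f)$.
\end{proof}

Since $\lambda_1(B_R)\to0$ as $R\to\infty$, every $\cS_\lambda$ is nonempty.

\section{Upper bound}\label{sec:upper}

Quadratic means preserve the class $\cS_\lambda$ and increase the form $K$.

\begin{lem}\label{lem:mean}
Let $0\le u\in L^2$, let $\pi$ be a probability measure on the isometries of $\Rd$, and let $w=\big(\int(u\circ T)^2\pi(dT)\big)^{1/2}$. Then
\[
K_w(f)\ge\int K_{u\circ T}(f)\,\pi(dT),\qquad f\in\Lip.
\]
If $u\in\cS_\lambda$, then $w\in\cS_\lambda$.
\end{lem}

\begin{proof}
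By the Cauchy--Schwarz inequality, $w(x)w(y)\ge\int u(Tx)u(Ty)\pi(dT)$. If $u\in\cS_\lambda$, then Minkowski's inequality and Lemma~\ref{lem:S} give
$P_tw\ge\big(\int[P_t(u\circ T)]^2\pi(dT)\big)^{1/2}\ge e^{-\lambda t}w$.
\end{proof}

Let $d\theta$ be the uniform probability on $S^{d-1}$. Unimodality enters the argument through the next lemma.

\begin{lem}\label{lem:sphere}
Let $k$ be bounded and nondecreasing on $[-1,1]$, and $k_1=\iint\theta\cdot\theta'\,k(\theta\cdot\theta')\,d\theta d\theta'$. Then $k_1\ge0$, and for $F,F'\in L^2(d\theta)$ with mean zero,
\[
\iint F(\theta)F'(\theta')k(\theta\cdot\theta')\,d\theta d\theta'\le k_1\|F\|_{L^2(d\theta)}\|F'\|_{L^2(d\theta)}.
\]
\end{lem}

\begin{proof}
Let $G_{l,d}$ be the Legendre polynomial of degree $l$ in dimension $d$, with $G_{l,d}(1)=1$. We use the following facts from \cite[Chapter~2]{AH}. By the Funk--Hecke formula, the kernel $k(\theta\cdot\theta')$ multiplies spherical harmonics of degree $l$ by
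\[
k_l=c_d\int_{-1}^1k(t)G_{l,d}(t)(1-t^2)^{(d-3)/2}\,dt,\qquad c_d>0.
\]
For $l=1$ this agrees with the notation of the lemma. Furthermore, $|G_{l,d}|\le1$ on $[-1,1]$, and for $l\ge1$,
\[
\frac{d}{dt}\Big[(1-t^2)^{(d-1)/2}G_{l-1,d+2}(t)\Big]=-(d-1)(1-t^2)^{(d-3)/2}G_{l,d}(t).
\]
Integration by parts yields
\[
k_l=\frac{c_d}{d-1}\int_{(-1,1)}(1-t^2)^{(d-1)/2}G_{l-1,d+2}(t)\,dk(t),\qquad l\ge1.
\]
Since $dk\ge0$ and $G_{0,d+2}=1$, we get $|k_l|\le k_1$ for all $l\ge1$.
\end{proof}

By a \emph{profile} we mean a bounded Lipschitz function $g:[0,\infty)\to[0,\infty)$ with $g(0)=0$. The vector field $\Phi_g(x)=g(|x|)x/|x|$ is then in $\Lip$.

\begin{lem}\label{lem:profile}
Let $0\le w\in L^2$ be radial.
\begin{itemize}
\item[(a)] Let $f\in\Lip$ be real, with mean zero on every sphere centered at $0$. Then $g(r)=\big(\int f(r\theta)^2d\theta\big)^{1/2}$ is a profile, and $K_w(\Phi_g)\le K_w(f)$.
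\item[(b)] If $g_0,\dots,g_N$ are profiles and $t_0,\dots,t_N\ge0$, then $g=(\sum t_jg_j^2)^{1/2}$ is a profile, and $K_w(\Phi_g)\le\sum t_jK_w(\Phi_{g_j})$.
\end{itemize}
\end{lem}

\begin{proof}
In both cases $g(0)=0$, and $g$ is Lipschitz by the triangle inequality. We write $K_w$ in polar coordinates $x=r\theta$, $y=s\theta'$ and fix $r\ne s$. Then $\nu(x-y)=k(\theta\cdot\theta')$, where $k(t)=\nu(\sqrt{r^2+s^2-2rst})$ is bounded and nondecreasing. With $k_0=\iint k(\theta\cdot\theta')\,d\theta d\theta'$ we have
\begin{equation}\label{eq:polar}
\iint|\Phi_g(r\theta)-\Phi_g(s\theta')|^2k(\theta\cdot\theta')\,d\theta d\theta'=k_0\big(g(r)^2+g(s)^2\big)-2k_1g(r)g(s).
\end{equation}
In case (a), Lemma~\ref{lem:sphere} shows that the same integral with $f$ in place of $\Phi_g$ is at least the right side of \eqref{eq:polar}. In case (b) we use \eqref{eq:polar}, $k_1\ge0$ and $g(r)g(s)\ge\sum t_jg_j(r)g_j(s)$.
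\end{proof}

\begin{rem}\label{rem:1d}
Let $w$ be radial. Split a real $f\in\Lip$ as $f=f_0+f_1$, where $f_0(x)=\int f(|x|\theta)\,d\theta$. Averaging over rotations shows that the mixed terms vanish:
\begin{equation}\label{eq:split}
K_w(f)=K_w(f_0)+K_w(f_1),\qquad\Var_w(f)=\Var_w(f_0)+\int f_1^2w^2.
\end{equation}
By Lemma~\ref{lem:profile}(a), to compute $\gamma(w)$ it suffices to test radial functions and the fields $\Phi_g$. Thus $\gamma(w)$ is the smaller of the values of two one-dimensional Rayleigh problems.
\end{rem}

For $a\in\Rd$ we define the radial function
\[
u^a(x)=\Big(\int u(a+|x|\theta)^2\,d\theta\Big)^{1/2}.
\]
It is the quadratic mean of the functions $u(a+R\,\cdot)$ over $R\in O(d)$.

\begin{thm}\label{thm:sym}
If $0\le u\in L^2$ and $u\ne0$, then there is $a\in\Rd$ such that $\gamma(u^a)\ge\gamma(u)$.
\end{thm}

\begin{proof}
Let $\|u\|=1$ and $\gamma=\gamma(u)$. If $f$ is radial or $f=\Phi_g$, then $|f(x)-f(y)|$ is invariant under simultaneous rotations of $x$ and $y$. For such $f$, Lemma~\ref{lem:mean} gives
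\begin{equation}\label{eq:transfer}
K_{u^a}(f)\ge K_{u(a+\cdot)}(f)\ge\gamma\Var_{u(a+\cdot)}(f).
\end{equation}
Suppose that $\gamma(u^a)<\gamma$ for every $a$. In particular, $\gamma>0$. For a profile $g$ we put
\[
Q(a,g)=K_{u^a}(\Phi_g)-\gamma\int|\Phi_g|^2(u^a)^2.
\]
This is continuous in $a$, because $\|u^a-u^b\|\le\|u(a+\cdot)-u(b+\cdot)\|$.

STEP 1. \emph{For every $a$ there is a profile $g$ with $Q(a,g)<0$.} Let $w=u^a$, and choose a real $f\in\Lip$ with $K_w(f)<\gamma\Var_w(f)$. The radial part $f_0$ has the same variance for $w$ and for $u(a+\cdot)$, so $K_w(f_0)\ge\gamma\Var_w(f_0)$ by \eqref{eq:transfer}. Now \eqref{eq:split} gives $K_w(f_1)<\gamma\int f_1^2w^2$, and we apply Lemma~\ref{lem:profile}(a) to $f_1$.

STEP 2. \emph{One profile serves for all distant centers.} Let $g_0(r)=r\wedge1$. As $|a|\to\infty$, the mass of $(u^a)^2$ leaves every compact set. By dominated convergence, $q_{\Phi_{g_0}}(x)\to0$ as $|x|\to\infty$. Hence $Q(a,g_0)\to-\gamma$, by \eqref{eq:q}. Also,
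\[
\frac a{|a|}\cdot\int\Phi_{g_0}(x-a)u(x)^2\,dx\to-1.
\]
We fix $R$ such that both quantities are negative for $|a|\ge R$.

STEP 3. \emph{Choice of the center.} By Step 1 and compactness, there are open sets $U_1,\dots,U_N\subset B_{R+1}$ which cover $\overline{B_R}$, and profiles $g_j$ with $Q(\cdot,g_j)<0$ on $U_j$. Let $t_0,\dots,t_N$ be a continuous partition of unity on $\Rd$ subordinate to $U_0=\{|a|>R\},U_1,\dots,U_N$, and let
\[
g_a=\Big(\sum_{j=0}^Nt_j(a)g_j^2\Big)^{1/2},\qquad F(a)=\int\Phi_{g_a}(x-a)u(x)^2\,dx.
\]
By Lemma~\ref{lem:profile}(b), $Q(a,g_a)<0$ for all $a$. The field $F$ is continuous. If $|a|=R+1$, then $g_a=g_0$ and $a\cdot F(a)<0$. By Brouwer's theorem, $F(a)=0$ for some $a$. For this $a$,
\[
\Var_{u(a+\cdot)}(\Phi_{g_a})=\int|\Phi_{g_a}(x)|^2u(a+x)^2\,dx=\int|\Phi_{g_a}|^2(u^a)^2.
\]
So \eqref{eq:transfer} yields $Q(a,g_a)\ge0$, a contradiction.
\end{proof}

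\begin{cor}\label{cor:upper}
For $\lambda>0$ we have $\gamma^*(\lambda)=\sup\{\gamma(u):u\in\cS_\lambda\}$, and the supremum is attained at a radial function. The function $\gamma^*$ is finite and upper semicontinuous. Every bounded open set $D$ satisfies
\[
\lambda_2(D)-\lambda_1(D)\le\gamma^*(\lambda_1(D)).
\]
\end{cor}

\begin{proof}
The equality follows from Theorem~\ref{thm:sym} and Lemma~\ref{lem:mean}. The bound for $D$ then follows from Lemma~\ref{lem:D}.

Let $\mu_n\to\lambda$, and let $u_n\in\cS_{\mu_n}$ be radial, with $\|u_n\|=1$ and $\gamma(u_n)\ge c>0$. Put $g(r)=(r-1)_+\wedge1$. The field $f=\Phi_g(\cdot/R)$ is odd, so it has mean zero for $u_n^2$. By \eqref{eq:q},
\begin{equation}\label{eq:tight}
c\int_{|x|>2R}u_n^2\le K_{u_n}(f)\le Ch(R),\qquad R>0,
\end{equation}
with an absolute constant $C$. By Lemma~\ref{lem:S}, $(u_n)$ is bounded in $\cF$. So a subsequence converges in $L^2$ to a radial $u\in\cS_\lambda$, and along it $\limsup\gamma(u_n)\le\gamma(u)<\infty$. Applying this to maximizing sequences, we get the remaining claims.
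\end{proof}

\section{Lower bound}\label{sec:lower}

We now show that each $u\in\cS_\lambda$ can be imitated by open sets. We first turn $u$ into the ground state of a potential, and then we replace the potential by holes.

\begin{lem}\label{lem:pot}
Let $u\in\cS_\lambda$ and $0<\eps<1$. There are an open set $G$ and a continuous function $V\ge0$ on $G$ such that
\[
\lambda_1(G,V)=\lambda,\qquad\lambda_2(G,V)\ge\lambda+(1-\eps)\gamma(u).
\]
\end{lem}

\begin{proof}
Let $\|u\|=1$ and $u_y=u(\cdot-y)$. Choose a probability density $\eta\in C_c^\infty(\Rd)$ such that $\|u_y-u_z\|^2\le\eps/2$ for $y,z\in\supp\eta$. Let $w=(u^2*\eta)^{1/2}$. This function is continuous, vanishes at infinity, and is smooth on $G=\{w>0\}$. By Lemma~\ref{lem:mean}, $w\in\cS_\lambda$.

We claim that $\gamma(w)\ge(1-\eps)\gamma(u)$. Let $f\in\Lip$ be real, $\int fw^2=0$, and $m_y=\int fu_y^2$. Then $\int m_y\eta(y)\,dy=0$, and
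\[
(m_y-m_z)^2\le\|u_y-u_z\|^2\int f^2(u_y+u_z)^2\le\eps\int f^2(u_y^2+u_z^2),\qquad y,z\in\supp\eta.
\]
Hence $\int m_y^2\eta(y)\,dy=\frac12\iint(m_y-m_z)^2\eta(y)\eta(z)\,dydz\le\eps\int f^2w^2$. By Lemma~\ref{lem:mean},
\[
K_w(f)\ge\gamma(u)\int\Big(\int f^2u_y^2-m_y^2\Big)\eta(y)\,dy\ge(1-\eps)\gamma(u)\int f^2w^2,
\]
as claimed.

The function $V=\lambda-Aw/w$ is continuous and nonnegative on $G$. We have
\begin{equation}\label{eq:weak}
\cE(w,v)+\int_GVwv=\lambda\int wv
\end{equation}
for $v\in C_c^\infty(G)$, hence for all $v\in\cF$ with compact support in $G$. Let $v\in C_c^\infty(G)$ and $f=v/w\in C_c^\infty(G)$. By \eqref{eq:gs} and \eqref{eq:weak},
\[
\cE_V(v)=\lambda\|v\|^2+K_w(f).
\]
So $\lambda_1(G,V)\ge\lambda$. Each two-dimensional space contains a nonzero $v\perp w$, and then $\int fw^2=0$. So $\lambda_2(G,V)\ge\lambda+\gamma(w)$.

Finally, let $v=(w-\delta)_+$, $\delta>0$. It has compact support in $G$, and $\cE(v)\le\cE(w,v)$, $v^2\le wv$. By \eqref{eq:weak}, $\cE_V(v)\le\lambda\int wv$. Letting $\delta\to0$, we get $\lambda_1(G,V)\le\lambda$.
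\end{proof}

We shall use the following standard criterion several times.

\begin{lem}\label{lem:lsc}
Let the open sets $G_n$ lie in a fixed ball. Suppose that whenever, along a subsequence, $u_n\in C_c^\infty(G_n)$, $u_n\to u$ in $L^2$ and $\cE_{V_n}(u_n)$ is bounded, then $u\in\cF_{G,V}$ and $\cE_V(u)\le\liminf\cE_{V_n}(u_n)$. Then $\liminf\lambda_k(G_n,V_n)\ge\lambda_k(G,V)$ for every $k$.
\end{lem}

\begin{proof}
We may assume that $\lambda_k(G_n,V_n)\to\mu<\infty$. Choose $L^2$-orthonormal bases of nearly optimal $k$-dimensional spaces. By compactness, along a subsequence they converge in $L^2$ to an orthonormal system. By the assumption, $\cE_V(u)\le\mu\|u\|^2$ on its span.
\end{proof}

The next lemma provides oscillating test functions in the manner of \cite{CM}. We define the size of the holes implicitly, so no estimates of capacity are needed.

\begin{lem}\label{lem:cell}
Let $m>0$. There are $\ell_n\to0$, $0<r_n\le\ell_n/4$ and $\ell_n\Z^d$-periodic functions $\zeta_n$ with the following properties. Let $H_n=\overline{B_{r_n}}+\ell_n\Z^d$ and $\varphi\in C_c^\infty(\Rd)$.
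\begin{itemize}
\item[(a)] $\varphi(1-\zeta_n)\in\cF_{G\setminus H_n}$ for every open $G\supset\supp\varphi$.
\item[(b)] If $(u_n)$ is bounded in $\cF$, $u_n\to u$ in $L^2$, and $\varphi u_n=0$ a.e.\ on $H_n$, then $\cE(u_n,\varphi\zeta_n)\to-m\int u\varphi$. The same holds along subsequences.
\item[(c)] $\varphi\zeta_n\to0$ in $L^2$ and weakly in $\cF$, and $\cE(\varphi\zeta_n)\to m\|\varphi\|^2$.
\end{itemize}
\end{lem}

\begin{proof}
Let $0<\ell\le1$. For an $\ell\Z^d$-periodic function $w$ with mean $\av{w}$ and Fourier coefficients $\hat w_j$ we put
\[
e(w)=\frac12\int\av{(w(\cdot+z)-w)^2}\,\nu(z)\,dz=\sum_{j\in\Z^d}\psi(2\pi j/\ell)|\hat w_j|^2.
\]
Let $\mathcal P$ be the Hilbert space with the squared norm $e(w)+\av{w^2}$. It embeds compactly in $L^2$ of the torus, and
\begin{equation}\label{eq:poinc}
e(w)\ge\psi_\ell\,\av{(w-\av w)^2},\qquad\text{where }\psi_\ell=\inf_{|\xi|\ge2\pi/\ell}\psi(\xi)\to\infty\text{ as }\ell\to0.
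\end{equation}
The integral of a nonnegative periodic function over a ball of fixed radius is at most a constant times its mean, uniformly in $\ell\le1$. This and the product rule for differences give
\begin{equation}\label{eq:cut}
\cE(\varphi w)+\|\varphi w\|^2\le C_\varphi\big(e(w)+\av{w^2}\big),\qquad w\in\mathcal P,
\end{equation}
with $C_\varphi$ independent of $\ell$.

STEP 1. \emph{The cell problem.} For $0<r\le\ell/4$ let $\mathcal P_r=\{w\in\mathcal P:w=0\text{ a.e.\ on }B_r\}$. Smooth functions vanishing near $\overline{B_r}$ are dense in $\mathcal P_r$. Indeed, a smooth partition of unity on the torus splits $w$ into pieces whose supports either miss $\overline{B_r}$ or lie in a ball $B(p,r/2)$ with $|p|=r$. We translate each piece of the second kind by $tp$, with small $t>0$, which moves its support off $\overline{B_r}$. Then we mollify. Both operations approximate the identity in $\mathcal P$.

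Let
\[
M(r)=\min\{e(w):w\in\mathcal P_r,\ \av w=1\}.
\]
The function $M$ is nondecreasing. It is left continuous by weak compactness, and right continuous by the density just proved. We have $M(0+)=0$, since $e(w)\le C\av{w^2+|\nabla w|^2}$ and points have zero $H^1$-capacity for $d\ge2$. By \eqref{eq:poinc}, $M(\ell/4)\ge|B_{1/4}|\psi_\ell$. So we can choose $\ell_n\to0$ and $r_n\le\ell_n/4$ with $M(r_n)=m$. Let $w_n$ be the minimizer and $\zeta_n=1-w_n$. Then
\[
e(\zeta_n)=m,\qquad\av{\zeta_n^2}\le m/\psi_{\ell_n}\to0.
\]
The density and \eqref{eq:cut} give (a), and \eqref{eq:cut} gives the two convergences $\varphi\zeta_n\to0$ in (c).

The Euler--Lagrange equation is $e(w_n,v)=m\av v$ for $v\in\mathcal P_{r_n}$. Let $v\in\cF$ have compact support and vanish a.e.\ on $H_n$. Applying the equation to $\sum_jv(\cdot+\ell_nj)$ and unfolding the integral, we obtain
\begin{equation}\label{eq:EL}
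\cE(\zeta_n,v)=-m\int v.
\end{equation}

STEP 2. \emph{Proof of (b).} Direct expansion gives
\begin{multline*}
\cE(u_n,\varphi\zeta_n)-\cE(\varphi u_n,\zeta_n)\\
=\frac12\iint(\varphi(x)-\varphi(y))\big[u_n(x)\zeta_n(y)-u_n(y)\zeta_n(x)\big]\nu(x-y)\,dxdy.
\end{multline*}
By \eqref{eq:EL}, it suffices to show that the right side tends to $0$. For fixed $z=y-x$ the integrand vanishes unless $x$ lies in one of two balls of fixed radius. The part with $|z|>\delta$ is thus at most $C_\delta\|u_n\|\av{\zeta_n^2}^{1/2}$, which tends to $0$. For $|z|\le\delta$ we write the bracket as
\[
\zeta_n(x)(u_n(x)-u_n(y))-u_n(x)(\zeta_n(x)-\zeta_n(y)).
\]
By the Cauchy--Schwarz inequality, this part is at most
\[
C_\varphi\Big(\int_{|z|\le\delta}|z|^2\nu(z)\,dz\Big)^{1/2}\Big(\av{\zeta_n^2}^{1/2}\cE(u_n)^{1/2}+\|u_n\|\,m^{1/2}\Big),
\]
which tends to $0$ with $\delta$, uniformly in $n$. This proves (b).

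Finally, (b) with $u_n=\varphi-\varphi\zeta_n$ gives the last claim in (c), because $\cE(\varphi,\varphi\zeta_n)\to0$.
\end{proof}

\begin{lem}\label{lem:cube}
Let $G$ be bounded and open, $V\ge0$ bounded, $Q\subset G$ an open cube, and $m>0$. There are sets $G_n$, each obtained from $G$ by removing finitely many disjoint closed balls contained in $Q$, such that
\[
\lambda_k(G_n,V)\to\lambda_k(G,V+m\mathbf 1_Q),\qquad k=1,2,\dots
\]
\end{lem}

\begin{proof}
We remove from $G$ those balls of $H_n$ which are contained in $Q$.

Let $u_n\in C_c^\infty(G_n)$ be bounded in $\cF$ and $u_n\to u$ in $L^2$. Then $u_n\to u$ weakly in $\cF$, so $u\in\cF_G$. If $\varphi\in C_c^\infty(Q)$, then $\varphi u_n=0$ on $H_n$ for large $n$. By Lemma~\ref{lem:cell}(b) and (c),
\[
0\le\cE(u_n-u+\varphi\zeta_n)=\cE(u_n)-\cE(u)-2m\int u\varphi+m\int\varphi^2+o(1).
\]
Letting $\varphi\to u\mathbf 1_Q$ in $L^2$, we get $\liminf\cE(u_n)\ge\cE(u)+m\int_Qu^2$. Lemma~\ref{lem:lsc} now bounds the lower limit of the eigenvalues.

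For the upper limit, let $\chi\in C_c^\infty(\Rd)$, $0\le\chi\le1$, and $\chi=1$ on $Q$. For $u\in C_c^\infty(G)$ we put
\[
T_nu=u-\chi u\zeta_n=(1-\chi)u+\chi u(1-\zeta_n).
\]
By Lemma~\ref{lem:cell}(a), $T_nu\in\cF_{G_n}$. By (c), $T_nu\to u$ in $L^2$ and $\cE_V(T_nu)\to\cE_V(u)+m\int\chi^2u^2$. As $T_n$ is linear, the convergence is uniform on the unit sphere of each finite-dimensional space. It remains to let $\chi\to\mathbf 1_Q$ a.e.
\end{proof}

By a \emph{perforated ball} we mean an open ball from which finitely many disjoint closed balls contained in it are removed. Such a set is connected and has $C^\infty$ boundary.

\begin{thm}\label{thm:perf}
Let $G$ be open, let $V\ge0$ be continuous on $G$, and let $\eps>0$. There is a perforated ball $D$ such that $|\lambda_k(D)-\lambda_k(G,V)|<\eps$ for $k=1,2$.
\end{thm}

\begin{proof}
For $k=1,2$ choose subspaces of $C_c^\infty(G)$ which realize $\lambda_k(G,V)$ up to $\eps/4$. Their elements are supported in a compact set $E\subset G$. Let $B\supset E$ be a ball and $V_n=V\mathbf 1_E+n\mathbf 1_{B\setminus E}$. Then $\lambda_k(B,V_n)\le\lambda_k(G,V)+\eps/4$. An $L^2$-limit of functions with bounded energies $\cE_{V_n}$ vanishes outside $E$, so it belongs to $\cF_{G,V}$. By Lemma~\ref{lem:lsc}, $\liminf\lambda_k(B,V_n)\ge\lambda_k(G,V)$. Thus it suffices to treat a bounded Borel potential on a ball $B$.

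Such a potential is the bounded a.e.\ limit of finite sums $\sum m_i\mathbf 1_{Q_i}$, where $m_i>0$ and $Q_i\subset B$ are disjoint open cubes. The eigenvalues converge: the lower limit is given by Lemma~\ref{lem:lsc}, and the upper limit by dominated convergence on a fixed trial space. Finally, Lemma~\ref{lem:cube} lets us replace the terms $m_i\mathbf 1_{Q_i}$ by holes, one after another, each time with an arbitrarily small error.
\end{proof}

\section{The range of the first two eigenvalues}\label{sec:range}

The next lemma is where jumps make the difference. If $u$ vanishes on a ball, then $Au$ is strictly negative there, which leaves room for a bump of height $\eps$. The bump contributes to $K$ at order $\eps$, but to the variance only at order $\eps^2$.

\begin{lem}\label{lem:improve}
Let $u\in\cS_\lambda$ vanish outside a compact set $E$, and let $\nu(r)>0$ for some $r>\diam E$. Then there are $0<\lambda'<\lambda$ and $\tilde u\in\cS_{\lambda'}$ such that $\gamma(\tilde u)>\gamma(u)$.
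\end{lem}

\begin{proof}
Near a point of $E$ with the largest first coordinate we find an open ball $U$ at positive distance from $E$, such that $|x-y|\le r$ for $x\in E$, $y\in U$. Let $0\le v\in C_c^\infty(U)$ and $\|u\|=\|v\|=1$. We put $\tilde u=u+\eps v$. Recall that $u$ is bounded, by Lemma~\ref{lem:S}.

On $U$ we have $Au=-\nu*u\le-\nu(r)\|u\|_1$, and $Av$ is bounded. So $A\tilde u\le0$ on $U$ if $\eps>0$ is small. Outside $\supp v$ we have $Av=-\nu*v\le-c_1u$, where $c_1=\nu(r)\|v\|_1/\|u\|_\infty$. So $A\tilde u\le(\lambda-c_1\eps)u$ there. These two open sets cover $\Rd$. Hence $\tilde u\in\cS_{\lambda-c_1\eps}$ for small $\eps$.

Let $f\in\Lip$ be real. Subtracting a constant, we assume that $\int fu^2=0$. Put $a=\int f^2u^2$, $b=\int f^2v^2$ and $c_2=\nu(r)/(\|u\|_\infty\|v\|_\infty)$. Then
\begin{align*}
K_{\tilde u}(f)&\ge K_u(f)+\eps\iint(f(x)-f(y))^2u(x)v(y)\nu(x-y)\,dxdy\\
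&\ge\gamma(u)a+c_2\eps\iint(f(x)-f(y))^2u(x)^2v(y)^2\,dxdy=\gamma(u)a+c_2\eps(a+b),
\end{align*}
while $\Var_{\tilde u}(f)\le a+\eps^2b$. Therefore $\gamma(\tilde u)\ge\min\{\gamma(u)+c_2\eps,\ c_2/\eps\}$, which exceeds $\gamma(u)$ for small $\eps$.
\end{proof}

In particular, if $\nu>0$, then every maximizer in Corollary~\ref{cor:upper} has unbounded support. We can now prove the main result.

\begin{thm}\label{thm:main}
\begin{itemize}
\item[(i)] The closure in $(0,\infty)^2$ of $\{(\lambda_1(D),\lambda_2(D)):D\subset\Rd\text{ is bounded and open}\}$ is
\[
\mathcal R=\{(\lambda,\mu):\ 0<\lambda\le\mu\le\lambda+\gamma^*(\lambda)\}.
\]
The closure is the same if $D$ runs only over perforated balls.
\item[(ii)] Let $D$ be bounded and open, and let $\nu(r)>0$ for some $r>\diam D$. Then
\[
\lambda_2(D)-\lambda_1(D)<\gamma^*(\lambda_1(D)),
\]
and there is a perforated ball $D'$ with $\lambda_1(D')<\lambda_1(D)$ and $\lambda_2(D')>\lambda_2(D)$.
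\end{itemize}
\end{thm}

\begin{proof}
(i) By Corollary~\ref{cor:upper}, $\mathcal R$ is closed in $(0,\infty)^2$ and contains all the pairs. Let $(\lambda,\mu)\in\mathcal R$. We apply Lemma~\ref{lem:pot} and Theorem~\ref{thm:perf} to a maximizer in $\cS_\lambda$ and to any element of $\cS_\mu$. This gives bounded open sets $D_n$ and $E_n$ with
\[
\lambda_1(D_n)\to\lambda,\qquad\liminf\lambda_2(D_n)\ge\lambda+\gamma^*(\lambda)\ge\mu,\qquad\lambda_1(E_n)\to\mu.
\]
If the supports of $u$ and $v$ are at distance $s>0$, then $|\cE(u,v)|\le\nu(s)\|u\|_1\|v\|_1$. So, as $|z|\to\infty$, the eigenvalues of $D_n\cup(E_n+z)$ converge to those of $D_n$ and $E_n$ listed together in increasing order. For suitable $z_n$ the first two eigenvalues of $D_n\cup(E_n+z_n)$ thus converge to $\lambda$ and $\mu$. By Theorem~\ref{thm:perf} with $V=0$, these sets may be replaced by perforated balls.

(ii) Let $\lambda=\lambda_1(D)$. We apply Lemma~\ref{lem:improve} to the ground state $\phi$. By Lemma~\ref{lem:D} and Corollary~\ref{cor:upper},
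\[
\lambda_2(D)-\lambda\le\gamma(\phi)<\gamma(\tilde u)\le\gamma^*(\lambda).
\]
We may increase $\lambda'<\lambda$ so that $\lambda'+\gamma(\tilde u)>\lambda_2(D)$. Then Lemma~\ref{lem:pot} for $\tilde u\in\cS_{\lambda'}$ and Theorem~\ref{thm:perf} produce $D'$.
\end{proof}

\section{Stable processes}\label{sec:stable}

In this section $0<\alpha<2$, $\psi(\xi)=|\xi|^\alpha$ and $A=(-\Delta)^{\alpha/2}$. The L\'evy density is
\[
\nu_\alpha(z)=\frac{\alpha2^{\alpha-1}\Gamma((d+\alpha)/2)}{\pi^{d/2}\Gamma(1-\alpha/2)}\,|z|^{-d-\alpha}.
\]
Let $\rho(x)=2/(1+|x|^2)$, and let $\sigma(x)=(\rho(x)x,1-\rho(x))\in S^d$ be the inverse stereographic projection. Its Jacobian is $\rho^d$. We use the conformal covariance of $A$, see \cite{Be}: if $Y$ is a spherical harmonic of degree $l$ on $S^d$, then
\begin{equation}\label{eq:conf}
A\big[\rho^{(d-\alpha)/2}\,Y\circ\sigma\big]=\kappa_l\,\rho^{(d+\alpha)/2}\,Y\circ\sigma,\qquad\kappa_l=\frac{\Gamma(l+(d+\alpha)/2)}{\Gamma(l+(d-\alpha)/2)}.
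\end{equation}
Accordingly, if $F\in C^\infty(S^d)$ vanishes near the north pole and $F=\sum F_l$ is its expansion in spherical harmonics, then
\begin{equation}\label{eq:confform}
\cE\big(\rho^{(d-\alpha)/2}F\circ\sigma\big)=\sum_{l\ge0}\kappa_l\|F_l\|_{L^2(S^d)}^2.
\end{equation}
We also use Hersch's lemma \cite{He,LY} in the following form: if $0\ne u\in L^2$, then $\int\sigma(x)u(a+tx)^2\,dx=0$ for some $a\in\Rd$ and $t>0$.

\begin{lem}\label{lem:hersch}
For $0\le u\in L^2$ we have
\[
K_u(\sigma)\le(\kappa_1-\kappa_0)\int\rho^\alpha u^2\le\frac{2\alpha}{d-\alpha}\,\cE(u).
\]
\end{lem}

\begin{proof}
Let $U=\rho^{(d-\alpha)/2}$. Since $|\sigma|=1$, \eqref{eq:conf} gives
\[
\frac12\int|\sigma(x)-\sigma(y)|^2U(y)\nu_\alpha(x-y)\,dy=\sigma(x)\cdot A(\sigma U)(x)-AU(x)=(\kappa_1-\kappa_0)\rho(x)^\alpha U(x).
\]
The first inequality now follows from $2u(x)u(y)\le u(x)^2U(y)/U(x)+u(y)^2U(x)/U(y)$. By \eqref{eq:confform}, $\kappa_0\int\rho^\alpha u^2\le\cE(u)$ for $u\in C_c^\infty(\Rd)$, hence for $u\in\cF$. Finally, $\kappa_1/\kappa_0=(d+\alpha)/(d-\alpha)$.
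\end{proof}

To see that this estimate is accurate for small $\alpha$, we introduce the form
\[
\cL(v)=(2\pi)^{-d}\int\log|\xi|\,|\hat v(\xi)|^2\,d\xi+\int\log(1+|x|^2)\,v(x)^2\,dx,\qquad v\in C_c^\infty(\Rd).
\]
Let $\mu_1\le\mu_2$ be its first two min-max values on $C_c^\infty(\Rd)$.

\begin{lem}\label{lem:log}
The number $\mu_1$ is finite, and $\mu_2\ge\mu_1+2/d$.
\end{lem}

\begin{proof}
Write $v=\rho^{d/2}F\circ\sigma$, so that $\|v\|=\|F\|_{L^2(S^d)}$. We differentiate \eqref{eq:confform} in $\alpha$ at $\alpha=0$ and get
\[
\cL(v)=\sum_{l\ge0}b_l\|F_l\|^2_{L^2(S^d)},\qquad b_l=\log2+\frac{\Gamma'(l+d/2)}{\Gamma(l+d/2)}.
\]
The numbers $b_l$ increase, so $\mu_1\ge b_0$ and $\mu_2\ge b_1=b_0+2/d$. They grow logarithmically, and the constant function is an $H^1(S^d)$-limit of smooth functions vanishing near the pole. Hence $\mu_1=b_0$.
\end{proof}

Let $\Lambda(d,\alpha)$ be the supremum of $\lambda_2(D)/\lambda_1(D)$ over bounded open sets $D$. Let $\Lambda(d,2)=j_{d/2}^2/j_{d/2-1}^2$ be the ratio for the Laplacian on a ball. Here $j_p$ is the first positive zero of the Bessel function $J_p$.

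\begin{thm}\label{thm:stable}
Let $d\ge2$ and $0<\alpha<2$. For every bounded open set $D$, in particular for the ball,
\[
\frac{\lambda_2(D)}{\lambda_1(D)}<\Lambda(d,\alpha)=1+\gamma^*(1)\le\frac{d+\alpha}{d-\alpha}.
\]
Furthermore,
\[
\lim_{\alpha\to0}\frac{\Lambda(d,\alpha)-1}{\alpha}=\frac2d,\qquad\lim_{\alpha\to2}\Lambda(d,\alpha)=\Lambda(d,2).
\]
\end{thm}

\begin{proof}
By scaling, $\gamma^*(\lambda)=\lambda\gamma^*(1)$. So the strict inequality and the equality follow from Theorem~\ref{thm:main}.

Let $u\in\cS_\lambda$. Translations and dilations preserve $\gamma(u)/\lambda$, so by Hersch's lemma we may assume that $\int\sigma u^2=0$. By Lemmas~\ref{lem:hersch} and~\ref{lem:S},
\[
\gamma(u)\|u\|^2\le K_u(\sigma)\le\frac{2\alpha}{d-\alpha}\lambda\|u\|^2.
\]
This gives the upper bound.

THE LIMIT $\alpha\to0$. Let $V(x)=\alpha\log(1+|x|^2)$. Since $|\xi|^\alpha\ge1+\alpha\log|\xi|$, we have $\lambda_2(\Rd,V)\ge1+\alpha\mu_2$. For each fixed $v\in C_c^\infty(\Rd)$, $\cE_V(v)=\|v\|^2+\alpha\cL(v)+o(\alpha)$. Hence $\lambda_1(\Rd,V)\le1+\alpha\mu_1+o(\alpha)$. By Theorem~\ref{thm:perf} and Lemma~\ref{lem:log}, $\Lambda(d,\alpha)\ge1+2\alpha/d+o(\alpha)$, which matches the upper bound.

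THE LIMIT $\alpha\to2$. The eigenvalues of the ball converge to those of the Laplacian \cite{CS}, so $\liminf\Lambda(d,\alpha)\ge\Lambda(d,2)$.

For the converse, let $\alpha_n\to2$, and let $u_n\in\cS_1$ be normalized radial maximizers for the index $\alpha_n$. Their gaps $\gamma_n=\Lambda(d,\alpha_n)-1$ stay away from $0$. By Lemma~\ref{lem:S}, $(u_n)$ is bounded in $H^{1/2}(\Rd)$, and \eqref{eq:tight} holds with $h(R)\le CR^{-\alpha_n}$, uniformly in $n$. Thus we may assume that $u_n\to u$ in $L^2$. The limit is radial, nonnegative, and $-\Delta u\le u$ in the sense of distributions.

Let $R=j_{d/2-1}$, and let $z$ be the ground state of the Laplacian on $B_R$, extended by zero. Its eigenvalue is $1$. The second eigenfunctions are the components of $z\Phi_g$ for a profile $g$, which we extend by the constant $g(R)$ beyond $R$. Ashbaugh and Benguria \cite{AB} proved that $g$ is nondecreasing and that $|\nabla\Phi_g|^2=g'(r)^2+(d-1)g(r)^2/r^2$ is nonincreasing in $r=|x|$. So
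\[
T=|\nabla\Phi_g|^2-(\Lambda(d,2)-1)g^2
\]
is radial and nonincreasing. By the ground state identity for the Laplacian, $\int Tz^2=0$. Hence there is $r_0\in(0,R)$ with $T\ge0$ for $r<r_0$ and $T\le0$ for $r>r_0$.

We claim that $\int Tu^2\le0$. After radial mollification we may assume that $u$ is smooth. Then $(r^{d-1}(u'z-uz'))'\ge0$ on $(0,R)$, so $u/z$ is nondecreasing there. With $c=u(r_0)/z(r_0)$ we get $T(u^2-c^2z^2)\le0$ on $\Rd$, and the claim follows.

The functions $q_{\Phi_g}$ for the indices $\alpha_n$ are uniformly bounded and converge a.e.\ to $|\nabla\Phi_g|^2$. Since $\Phi_g$ is odd, \eqref{eq:q} gives
\[
\limsup\gamma_n\int g^2u^2\le\limsup K_{u_n}(\Phi_g)\le\int|\nabla\Phi_g|^2u^2\le(\Lambda(d,2)-1)\int g^2u^2.
\]
As $g>0$ on $(0,\infty)$, the proof is complete.
\end{proof}

\section{Examples}\label{sec:ex}

\begin{exmp}\label{ex:geo}
Let $0<\beta\le2$ and $\psi(\xi)=\log(1+|\xi|^\beta)$. This is the geometric stable process, whose exponent fails the lower scaling condition of \cite{BGR}. We show that
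\[
\lambda_2(D)-\lambda_1(D)<\frac{2\beta}d\qquad\text{for every bounded open set }D,
\]
and that the constant is the best possible.

Let $s_t$ be the transition density for the exponent $|\xi|^\beta$, and let $\omega_d$ be the area of $S^{d-1}$. By subordination and scaling,
\[
0<\nu(z)=\int_0^\infty s_t(z)e^{-t}\,\frac{dt}t\le\int_0^\infty s_t(z)\,\frac{dt}t=\frac{\beta}{\omega_d|z|^d}.
\]
So $K_u\le\beta K_u^0$, where $K^0$ is defined with the kernel $|z|^{-d}/\omega_d$. As $\alpha\to0$, we have $\nu_\alpha(z)/\alpha\to|z|^{-d}/\omega_d$ and $(\kappa_1-\kappa_0)/\alpha\to2/d$. By Lemma~\ref{lem:hersch} and Fatou's lemma, $K^0_u(\sigma)\le(2/d)\|u\|^2$ for $0\le u\in L^2$. By a change of variables, the same holds for $f=\sigma((\cdot-a)/t)$ in place of $\sigma$. Hersch's lemma yields $\gamma^*(\lambda)\le2\beta/d$ for all $\lambda$, and Theorem~\ref{thm:main}(ii) gives the strict inequality.

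For optimality, let $V_t(x)=\beta\log(1+|x/t|^2)$ and $v_t=t^{-d/2}v(\cdot/t)$, where $v\in C_c^\infty(\Rd)$. Then
\[
\cE_{V_t}(v_t)=\beta\log(1/t)\|v\|^2+\beta\cL(v)+(2\pi)^{-d}\int\log\big(1+t^\beta|\xi|^{-\beta}\big)|\hat v(\xi)|^2\,d\xi.
\]
The last term is nonnegative, and for fixed $v$ it vanishes as $t\to0$. By Lemma~\ref{lem:log},
\[
\liminf_{t\to0}\big(\lambda_2(\Rd,V_t)-\lambda_1(\Rd,V_t)\big)\ge2\beta/d,
\]
and Theorem~\ref{thm:perf} transfers this to perforated balls.
\end{exmp}

\begin{exmp}
Consider Brownian motion subordinated by a driftless subordinator with infinite L\'evy measure. Then $\nu>0$, so both parts of Theorem~\ref{thm:main} hold for all bounded open sets. This covers the relativistic stable processes and sums of independent isotropic stable processes of indices below $2$.
\end{exmp}

\begin{exmp}
Let $\nu(z)=|z|^{-d-\alpha}\mathbf 1_{B_1}(z)$, $0<\alpha<2$. For this truncated stable process, Theorem~\ref{thm:main}(i) holds without restrictions, and part (ii) applies whenever $\diam D<1$.
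\end{exmp}

\end{document}
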